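# The Rodriguez Villegas conjectures on linear Mahler measures in four and five variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two conjectures of Rodriguez Villegas that express $m(1+x_1+\dots+x_4)$ and $m(1+x_1+\dots+x_5)$ as non-critical $L$-values of modular forms. Two conjectures of Broadhurst and Mellit on determinants of Bessel moments follow.

## 1. Introduction

Let $S_n$ be a sum of $n$ independent uniform points of the unit circle. Then
$$\mu_n=\mathbb E\log|S_n|=m(1+x_1+\dots+x_{n-1})$$
is a logarithmic Mahler measure. Write $\eta_d=\eta(d\tau)$ and
$$f_3=\eta_3^3\eta_5^3+\eta_1^3\eta_{15}^3,\qquad f_4=(\eta_1\eta_2\eta_3\eta_6)^2 .$$

**Theorem A.** $\displaystyle \mu_6=-8L'(f_4,-1)=3\Big(\frac{\sqrt6}{\pi}\Big)^6L(f_4,5)$.

**Theorem B.** $\displaystyle \mu_5=-L'(f_3,-1)=6\Big(\frac{\sqrt{15}}{2\pi}\Big)^5L(f_3,4)$.

In each theorem the second equality is the functional equation.

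**Previous results.** Smyth [Sm] evaluated $\mu_3$ and $\mu_4=7\zeta(3)/(2\pi^2)$ in 1981. Rodriguez Villegas conjectured Theorems A and B [BLRD], and they were checked to several hundred digits [BB]. The best previous results were reformulations:

- Borwein, Straub, Wan and Zudilin [BSWZ] found the densities of $|S_3|$ and $|S_4|$ in hypergeometric form. Straub and Zudilin [SZ] deduced modular integrals for $\mu_5$ and $\mu_6$.
- Shinder and Vlasenko [SV] expressed $\mu_5$ through double $L$-values of meromorphic modular forms.
- Zhou [Z2] proved that the two determinants below equal $2\pi^3\mu_5/15^{3/2}$ and $\pi^4\mu_6/96$.

For the general cohomological framework see Trieu [T]. To my knowledge, neither theorem was known unconditionally, even up to a rational factor.

Put $M(a,b;n)=\int_0^\infty I_0(t)^aK_0(t)^bt^n\,dt$. Together with [Z2], the theorems prove the following evaluations, found numerically by Broadhurst and Mellit [Br].

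**Corollary.**
$$\det\begin{pmatrix}M(0,5;1)&M(0,5;3)\\M(2,3;1)&M(2,3;3)\end{pmatrix}=\frac{45L(f_3,4)}{8\pi^2},\qquad
\det\begin{pmatrix}M(0,6;1)&M(0,6;3)\\M(2,4;1)&M(2,4;3)\end{pmatrix}=\frac{27L(f_4,5)}{4\pi^2}.$$

**Method.** Our argument has some parallels with Zhou's proof of Laporta's sunrise formulae [Z1]. He uses Neumann's addition formula to reduce a Bessel moment to a single integral of a lower-order, modular function. He then regroups the factors of a Mellin convolution and removes unwanted terms by exact linear relations. The small-argument limit of the addition formula for $K_0$ is Jensen's formula. As in [SZ], it gives
$$\mu_{k+l}=\mathbb E\log\max(|S_k|,|S'_l|)\tag{1}$$
for independent walks $S_k,S'_l$. The new steps are the following.

For $\mu_6$, we deform the integral in an elliptic parameter, an idea of Brunault and Zudilin [BZ]. The Jacobian of our deformation does not depend on that parameter. This leaves a Mellin convolution of two Eisenstein series, which we regroup by the substitution of Rogers and Zudilin [RZ].

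For $\mu_5$, we convert the integral into a double lattice sum over $\mathbb Q(\sqrt{-15})$. We evaluate it using six instances of one rational function identity, modelled on Sczech's cocycles [Sc].

Throughout, $D=q\,d/dq$. No step relies on numerical approximation.

## 2. Proof of Theorem A

### 2.1 Two families with constant Jacobian

Let $\theta_i$ be Jacobi's theta functions with nome $q=e^{-\pi y}$. For $0<z<2\pi$ put
$$u_0(z)=\log\frac{\theta_1(z/2)}{\theta_4(z/2)}=\frac{\log q}4+\log\Big(2\sin\frac z2\Big)+2\sum_{m\ge1}\frac{\cos mz}{m}\frac{q^m}{1+q^m},$$
$$A_0(z)=2\sum_{m,n\ge1}(-1)^{n-1}\frac nm\sin(mz)\,q^{mn}.$$
For $0<z<\pi$ put $u_1(z)=u_0(z)-u_0(z+\pi)$ and $A_1(z)=A_0(z)-A_0(z+\pi)$. Then
$$\partial_zA_0=Du_0-\tfrac14,\qquad \partial_zA_1=Du_1,\qquad A_0(\pi)=0,\qquad u_1(\pi/2)=0.\tag{2}$$

By Jacobi's imaginary transformation,
$$e^{u_0}=\frac{\sum_{k\in\mathbb Z}(-1)^ke^{-(z-\pi-2\pi k)^2/(4\pi y)}}{\sum_{k\in\mathbb Z}e^{-(z-\pi-2\pi k)^2/(4\pi y)}} .$$
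Hence, as $q\to1$, the $u_j$ and all their derivatives tend to $0$ exponentially in $1/y$, locally uniformly in $z$. By (2), the $A_j$ and their derivatives stay bounded.

**Lemma 1.** The function $J_j=(Du_j)^2-\partial_zu_j\,DA_j$ is independent of $z$. In terms of theta constants,
$$J_0=\tfrac1{16}\theta_4^8,\qquad J_1=-\tfrac14\theta_2^4\theta_4^4 .$$

*Proof.* Define, by Abel summation,
$$C_k(z)=\frac12\sum_{n\in\mathbb Z}(-1)^nn^k\cot\frac{z-in\log q}{2}.$$
Expanding in $q$ gives $\partial_zu_0=C_0$, $Du_0=-iC_1$ and $DA_0=-C_2$. So $J_0=C_0C_2-C_1^2$.

The shift $z\mapsto z-i\log q$ sends $(C_0,C_1,C_2)$ to $-(C_0,\ C_1-C_0,\ C_2-2C_1+C_0)$. Thus $J_0$ is elliptic in $z$. Its only possible pole is at $z=0$. There $C_0$ has a simple pole, $C_1$ is regular and $C_2$ vanishes. Hence $J_0$ is constant. The same argument, applied to $C_k(z)-C_k(z+\pi)$ at $z=0$ and $z=\pi$, shows that $J_1$ is constant.

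At $z=\pi$ we get $J_0=(D\log(\theta_2/\theta_3))^2=\theta_4^8/16$.

As $z\to0$ we have $e^{u_1}\sim z\theta_3^2/2$, so
$$J_1=(D\log\theta_3^2)^2-D^2\log\theta_3^2=\theta_3^2D^2(\theta_3^{-2})=-4q+32q^2+\cdots.$$
Since $\theta_3^{-2}$ has weight $-1$, Bol's identity shows that $J_1\in M_4(\Gamma(2))$. A form in this space is determined by its first three coefficients. ∎

Jacobi's eight-square formulae and the inversion $y\mapsto1/y$ now give
$$J_0=\frac1{16}+\sum_{k,l\ge1}(-1)^ll^3q^{kl},\qquad J_j=y^{-4}\sum_{\substack{k,l\ge1\\k\text{ odd}}}b_j(l)\,l^3e^{-\pi kl/y},\tag{3}$$
where $b_0(l)=1+(-1)^l$ and $b_1(l)=4(-1)^l$.

### 2.2 The three-step distribution

Let $P(t)=\mathbb P(|S_3|^2\le t)$ and $t_j(q)=\exp(4u_j(2\pi/3))$.

**Lemma 2.** As $q$ runs from $0$ to $1$, $t_0$ runs from $0$ to $1$ and $t_1$ runs from $9$ to $1$. Moreover
$$P(t_0)=\frac3\pi A_0(2\pi/3),\qquad 1-P(t_1)=\frac3\pi A_1(2\pi/3).$$

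*Proof.* In this proof write $q=e^{2\pi i\tau}$. The series for $u_j$ give
$$t_0(q)=9\frac{\eta_1^4\eta_6^8}{\eta_2^8\eta_3^4},\qquad t^*(q):=t_1(-q)=9\frac{\eta_2^4\eta_3^8}{\eta_1^8\eta_6^4}=9+72q+\cdots.$$
Let $E(\tau)=\sum_{m,n\ge1}\chi_{-3}(m)n^2q^{mn}\in M_3(\Gamma_0(3),\chi_{-3})$. For small $q>0$, [SZ, §5] gives
$$D\,P(t_0)=\frac{3\sqrt3}{\pi}\big(E(\tau)-8E(2\tau)\big).$$
This is the first formula for small $q$.

By [BSWZ, §3], the density is
$$\rho(t)=P'(t)=\frac{\sqrt3}{\pi(3+t)}\,{}_2F_1\Big(\tfrac13,\tfrac23;1;\frac{t(9-t)^2}{(3+t)^3}\Big).$$
On both $(0,1)$ and $(1,9)$ it satisfies $(t(t-1)(t-9)\rho')'+(t-3)\rho=0$. On $(1,9)$ it is the unique solution that is analytic at $9$ with $\rho(9)=1/(4\sqrt3\pi)$.

The function $w=(E(\tau)-8E(2\tau))/Dt_0$ solves this equation in the variable $t_0$. It has weight one on $\Gamma_1(6)$, so $\tau w$ is also a solution. Put $W\tau=(2\tau-1)/(6\tau-2)$. The transformation laws of $\eta$ and $E$ give
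$$t_0\circ W=t^*,\qquad E(W\tau)-8E(2W\tau)=8(3\tau-1)^3\big(E(\tau)+E(2\tau)\big).$$
Evaluating the solution $(3\tau-1)w$ at $W\tau$ shows that $(E(\tau)+E(2\tau))/Dt^*$ solves the equation in the variable $t^*$. It is analytic at $t^*=9$. Therefore
$$\rho(t^*)Dt^*=\frac{6\sqrt3}{\pi}\big(E(\tau)+E(2\tau)\big)=\frac{6\sqrt3}{\pi}\sum_{m\text{ odd},\ n}\chi_{-3}(m)n^2q^{mn}.$$
Integrating and replacing $q$ by $-q$ gives the second formula for small $q$.

By §2.1, $t_j\to1$ as $q\to1$. The functions $t_0$ and $t^*$ are Hauptmoduln for $\Gamma_0(6)$, so they omit the cusp values $0,1,9$ in the upper half-plane. Both formulae therefore continue analytically to $0<q<1$. ∎

### 2.3 Reduction to a convolution

For $p=1,2$ put $I_{j,p}(z)=\int_0^1A_j^p\,Du_j\,dq/q$. By (1),
$$\mu_6=\log3-\frac12\int_0^9P^2\frac{dt}t,\qquad \mu_4=\frac12\int_1^9(1-P)\frac{dt}t .$$
Lemma 2 turns this into
$$\mu_6=2\mu_4+\frac{18}{\pi^2}\big(I_{1,2}-I_{0,2}\big)(2\pi/3).\tag{4}$$

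We use the identity
$$\partial_z(A^pDu)-D(A^p\partial_zu)=pA^{p-1}(\partial_zA\,Du-\partial_zu\,DA).$$
The term $A_j^p\partial_zu_j$ vanishes at $q=0$ and at $q=1$. So (2) gives
$$I_{1,2}'=2\int_0^1A_1J_1\frac{dq}q,\qquad I_{0,2}'=2\int_0^1A_0J_0\frac{dq}q-\frac12I_{0,1},$$
$$I_{0,1}'=\int_0^1\Big(J_0-\frac1{16}\Big)\frac{dq}q+\frac14\log\Big(2\sin\frac z2\Big).$$

By (3), the last integral is the value at $s=1$ of $\Gamma(s)\zeta(s)(2^{4-s}-1)\zeta(s-3)$. This value is $7\zeta'(-2)=-7\zeta(3)/(4\pi^2)$. Since $I_{0,1}(\pi)=0$,
$$I_{0,1}=\frac{7\zeta(3)}{4\pi^2}(\pi-z)-\frac14\sum_{m\ge1}\frac{\sin mz}{m^2},\qquad \int_{2\pi/3}^\pi I_{0,1}\,dz=\frac{\zeta(3)}{48}.$$

Now integrate in $z$, using $I_{0,2}(\pi)=I_{1,2}(\pi/2)=0$ and Lemma 1. With Smyth's value of $\mu_4$, (4) becomes
$$\mu_6=\frac{109\zeta(3)}{16\pi^2}+\frac{36}{\pi}\int_0^\infty(B_0J_0+B_1J_1)\,dy,\tag{5}$$
where $B_0=\int_{2\pi/3}^\pi A_0\,dz$ and $B_1=\int_{\pi/2}^{2\pi/3}A_1\,dz$. Explicitly,
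$$B_j=\sum_{m,n\ge1}\frac{a_j(m)}{m^2}(-1)^{n-1}n\,e^{-\pi mny},$$
$$a_0(m)=1-4\cdot\mathbf 1_{2\mid m}+3\cdot\mathbf 1_{3\mid m},\qquad a_1(m)=2(1-\mathbf 1_{2\mid m})(1-3\cdot\mathbf 1_{3\mid m}).$$

### 2.4 Regrouping the convolution

Insert (3) into (5). The fourfold series may be integrated termwise, because $mny+kl/y\ge2\sqrt{mnkl}$. In each term substitute $y\mapsto ly/m$, as in [RZ]. This gives
$$\int_0^\infty B_jJ_j\,dy=\int_0^\infty\Big(\sum_{n,l}(-1)^{n-1}n\,b_j(l)e^{-\pi nly}\Big)\Big(\sum_{m,\ k\text{ odd}}m\,a_j(m)e^{-\pi km/y}\Big)\frac{dy}{y^4}.$$

Put $r=e^{-\pi y/3}$ and $\ell_d=\sum_n\sigma_1(n)r^{dn}$. The first factor is $g_j$, where
$$g_0=2\ell_6-8\ell_{12},\qquad g_1=-4\ell_3+24\ell_6-32\ell_{12}.$$
The second factor is $\sum_dc_d\sum_n\sigma_1(n)e^{-\pi dn/y}$. For $d=1,2,3,4,6,12$, the coefficients $c_d$ are
$$(1,-9,9,8,-9,0)\ \text{ if }j=0,\qquad (2,-6,-18,4,54,-36)\ \text{ if }j=1.$$
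In both cases $\sum c_d=\sum c_d/d=\sum c_d/d^2=0$. By the inversion formula for $E_2$, the second factor equals $-4y^2\sum c_dd^{-2}\ell_{12/d}=y^2h_j$, where
$$h_0=\ell_2-2\ell_3-4\ell_4+9\ell_6-4\ell_{12},\qquad h_1=\ell_1-6\ell_2-\ell_3+8\ell_4+6\ell_6-8\ell_{12}.$$

Let $F=g_0h_0+g_1h_1$, and let $L(F,s)$ be the Dirichlet series of its coefficients in $r$. The function $F$ decays exponentially at both ends of $(0,\infty)$. So $\int_0^\infty Fy^{s-1}dy=(3/\pi)^s\Gamma(s)L(F,s)$ is entire. Taking $s=-1$ in this formula, (5) becomes
$$\mu_6=\frac{109\zeta(3)}{16\pi^2}-12L'(F,-1).\tag{6}$$

With $r$ as the nome, the four series $h_0$, $h_1$, $g_1+\frac12$ and $g_0+\frac14-\frac1{72}E_2$ lie in $M_2(\Gamma_0(12))$. Write $\dot h_0=r\,dh_0/dr$. The Serre derivative $\dot h_0-\frac16E_2h_0$ is modular, so
$$G=F+\tfrac14h_0+\tfrac12h_1-\tfrac1{12}\dot h_0\in M_4(\Gamma_0(12)).$$
With $s_d=\sum_n\sigma_3(n)r^{dn}$, we claim that
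$$G=\tfrac25f_4(r)+\tfrac2{15}f_4(r^2)+\tfrac1{20}(2s_1-33s_2+16s_4-2s_3+33s_6-16s_{12}).\tag{7}$$
The right side also lies in $M_4(\Gamma_0(12))$, and the Sturm bound is $8$. Both sides equal
$$\tfrac1{12}(6r-17r^2+18r^3-65r^4+180r^5-219r^6+336r^7-689r^8)+O(r^9),$$
which proves (7).

The Eisenstein part of (7) has Dirichlet series
$$\tfrac1{20}(1-2^{4-s})(2-2^{-s})(1-3^{-s})\zeta(s)\zeta(s-3),$$
which has a double zero at $s=-1$. Since $L(f_4,-1)=0$, we get $L'(G,-1)=\frac23L'(f_4,-1)$.

Put $c=\zeta(-1)\zeta'(-2)=\zeta(3)/(48\pi^2)$. From $L(\ell_d,s)=d^{-s}\zeta(s)\zeta(s-1)$ we find
$$L'(h_0,-1)=-14c,\qquad L'(h_1,-1)=-42c,\qquad L'(\dot h_0,-1)=33c.$$
Hence $L'(F,-1)=\frac23L'(f_4,-1)+\frac{109}4c$. The $\zeta(3)$ terms in (6) cancel, and $\mu_6=-8L'(f_4,-1)$. ∎

## 3. The five-step measure as a lattice sum

### 3.1 A modular integral

Now let $\tau=\frac12+iv$ and $q=e^{2\pi i\tau}$. Put
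$$t=-64\Big(\frac{\eta_2\eta_6}{\eta_1\eta_3}\Big)^6,\qquad \varpi=\frac{(\eta_1\eta_3)^4}{(\eta_2\eta_6)^2}.$$
We use the following facts from [BSWZ, §4] and [SZ, §6].

- As $v$ decreases from $\infty$ to $1/\sqrt{12}$, $t$ runs from $0$ to $4$. The density of $|S_4|^2$ at $t$ is $3v\varpi/(4\pi)$.
- Both $t$ and $v\varpi$ are invariant under the Atkin–Lehner involution $v\mapsto1/(12v)$.
- We have $t=1$ at $v_0=\sqrt{15}/6$ and at $v_1=1/(12v_0)=1/(2\sqrt{15})$.

Let $o(c)$ be the indicator of the odd integers, and put
$$\beta(c)=o(c)(1-9\cdot\mathbf 1_{3\mid c}),\qquad \varepsilon(c)=(-1)^c(1+3\cdot\mathbf 1_{3\mid c}),\qquad \mathcal E=\sum_{m,n\ge1}\beta(m)n^3q^{mn}.$$
The forms $-\varpi Dt/64$ and $\mathcal E$ lie in $M_4(\Gamma_0(6))$. Both begin $q+8q^2+19q^3+64q^4$, so they are equal. By (1), $\mu_5=\mu_4-\mathbb E\log\min(|S_4|,1)$. Therefore
$$\mu_5=\mu_4+48\int_{v_j}^\infty v\,\mathcal E\log t\,dv\qquad(j=0,1).\tag{8}$$
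The case $j=1$ follows from $j=0$, since the involution shows that the integral over $[v_1,v_0]$ vanishes.

### 3.2 The lattice sum

Define
$$\phi_0(c,c')=o(c)(-1)^{c'}\big(-2+6\cdot\mathbf 1_{3\mid c'}-36\cdot\mathbf 1_{3\mid c}\mathbf 1_{3\mid c'}\big),\qquad \phi(c,c')=\phi_0(c,c')-\phi_0(c',c).$$
The function $\phi$ is antisymmetric, and it is even and $6$-periodic in each variable. It is determined by
$$\phi(1,0)=4,\quad\phi(2,0)=0,\quad\phi(3,0)=-32,\quad\phi(1,2)=\phi(3,2)=-2,\quad\phi(1,3)=-6.$$
These values give
$$\phi(c,0)=4\beta(c),\qquad \phi(c,c')-\tfrac12\big(\phi(c,c'+c)+\phi(c,c'-c)\big)=\beta(c)\varepsilon(c').\tag{9}$$

The lattice $\Lambda=\mathbb Z\tau+\mathbb Z$ is stable under complex conjugation. We regard $o,\beta,\varepsilon,\phi$ as functions of lattice points $c\tau+d$ through the row index $c$. From now on $x,y,z$ are complex numbers with $x+y+z=0$, and all sums omit undefined terms. Put
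$$\kappa(x,y)=\frac1{|z|^2}\Big(\frac1{x^3\bar y}-\frac1{\bar xy^3}\Big),\qquad \Phi(v)=\sum_{x,y\in\Lambda}\phi(x,y)\kappa(x,y)-4\sum_{x\in\Lambda}\frac{\beta(x)}{x^4\bar x^2}.$$
The weighted AM–GM inequality gives
$$|\kappa|\ll|xy|^{-3}+|yz|^{-3}+|zx|^{-3},\tag{10}$$
and the same bound holds for $v\,\partial_v\kappa$. So the series converges absolutely and may be differentiated termwise.

**Proposition 3.** For $j=0,1$ we have $\displaystyle\mu_5=\frac{9}{2\pi^5}v_j^3\Phi(v_j)$.

*Proof.* By (8) and Smyth's value of $\mu_4$, it suffices to show
$$\frac d{dv}(v^3\Phi)=-\frac{32\pi^5}3v\,\mathcal E\log t,\qquad \lim_{v\to\infty}v^3\Phi=\frac79\pi^3\zeta(3).\tag{11}$$

*The derivative.* Let $\mathcal N=-(\bar x\partial_x+x\partial_{\bar x}+\bar y\partial_y+y\partial_{\bar y})$. We have $v\partial_vx=(x-\bar x)/2$. So a function $R$ that is homogeneous of degree $-6$ satisfies $\frac d{dv}(v^3R)=\frac12v^2\mathcal NR$.

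Put $g(w)=|w|^{-2}$ and $g^*(w)=\bar w^{-2}-w^{-2}$. Partial fractions give
$$\mathcal N\kappa=H(x,y)-H(y,x)-\frac1{|z|^2}\Big(\frac1{x^2\bar y^2}-\frac1{\bar x^2y^2}\Big),\tag{12}$$
$$H(x,y)=\frac{3\,(g(y)-g(z))}{x^4}+\frac{g^*(y)-g^*(z)}{x^3\bar x}-\frac2{x^3y^2\bar y}.$$
Each of the three terms of $H$ is absolutely summable, because $\sum_y|g(y)-g(z)|\ll\log(2+|x|)$, and likewise for $g^*$.

Sum (12) against $\phi$. Its last term contributes $0$, by conjugation. The last term of $H$ contributes $0$, because it is odd in $y$ and $\phi(x,\pm x)=0$. For fixed $x$, sum over $y$ in large discs and shift the variable in $g(z)$. By (9) and the evenness of $g$,
$$\sum_y\phi(x,y)(g(y)-g(z))=\beta(x)\sum_{w\ne0}\varepsilon(w)g(w)+4\beta(x)g(x).$$
The same holds for $g^*$, and $\sum\varepsilon g^*=0$ by conjugation. Hence
$$\sum\phi\,\mathcal N\kappa=6\sum\frac{\beta(x)}{x^4}\sum\frac{\varepsilon(w)}{|w|^2}+4\sum\beta(x)\Big(\frac4{x^5\bar x}+\frac2{x^3\bar x^3}\Big).$$
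The last bracket is $\mathcal N(x^{-4}\bar x^{-2})$. Therefore
$$\frac d{dv}(v^3\Phi)=3v^2\sum\frac{\beta(x)}{x^4}\sum\frac{\varepsilon(w)}{|w|^2}.$$

The first sum is $\frac{16}3\pi^4\mathcal E$, by Lipschitz's formula. The second may be summed by rows, because $\varepsilon(w+3\tau)=-\varepsilon(w)$, and pairing these terms makes it absolutely convergent. This gives
$$v\sum\frac{\varepsilon(w)}{|w|^2}=\frac{4\pi^2v}3-4\pi\log2+4\pi\sum_{m,n\ge1}\frac{\varepsilon(m)}mq^{mn}=-\frac{2\pi}3\log t .$$
The first part of (11) follows.

*The limit.* The single sum in $\Phi$ is $O(v^{-5})$. The double sum equals $2\sum\phi(x,y)x^{-3}\bar y^{-1}|z|^{-2}$. Over the non-real lattice points, $\sum|x|^{-3}=O(v^{-2})$.

- Terms with $z$ real have $\phi=0$.
- Terms with none of $x,y,z$ real contribute $O(v^{-4})$, by the estimate used in (10).
- Terms with only $y=n$ real contribute $O(v^{-7/2})$, since $\sum_n|n|^{-1}|x+n|^{-2}=O(v^{-3/2})$ by Cauchy–Schwarz.

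There remain the terms with $x=\pm n$, $n\ge1$. On the row with index $c\neq0$, the sum
$$\sum_y\bar y^{-1}\big(|y+n|^{-2}-|y-n|^{-2}\big)$$
is $O(n|cv|^{-3})$, uniformly. For fixed $n$, its product with $|cv|^3$ tends to
$$2n\int_{\mathbb R}\frac{-2\xi^2\,d\xi}{(1+\xi^2)^3}=-\frac{\pi n}2 .$$
By dominated convergence,
$$\lim v^3\Phi=-\pi\zeta(2)\sum_{c\ne0}\frac{\phi(0,c)}{|c|^3}=\frac{4\pi^3}3\sum_{c\ge1}\frac{\beta(c)}{c^3}=\frac79\pi^3\zeta(3).\qquad∎$$

## 4. Proof of Theorem B

### 4.1 Passing to ideals

Let $\delta=\sqrt{-15}$, $\omega=(1+\delta)/2$, $\gamma=1+\omega$ and $\mathcal O=\mathbb Z[\omega]$. Thus $\omega^2=\omega-4$. The class number is two. The ideals $\mathfrak p=(2,\omega)$ and $\mathfrak t=(3,\gamma)$ are not principal, and
$$(2)=\mathfrak p\bar{\mathfrak p},\qquad(3)=\mathfrak t^2,\qquad(\omega)=\mathfrak p^2,\qquad(\gamma)=\bar{\mathfrak p}\mathfrak t .$$

Let $\Psi$ be the character of fractional ideals with $\Psi((\alpha))=\alpha^4\bar\alpha^2$ and $\Psi(\mathfrak t)=-27$. Then $\Psi(\mathfrak p)=4\omega$. The CM form
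$$\sum_{\mathfrak a}\Psi(\mathfrak a)N\mathfrak a^{-2}q^{N\mathfrak a}=q+q^2-3q^3-3q^4+5q^5-3q^6+\cdots$$
equals $f_3$, by the Sturm bound. Let $\mathfrak m$ run over the class representatives $\mathcal O$ and $\mathfrak t^{-1}$. Then
$$\mathcal L:=\sum_{\mathfrak m}\Psi(\mathfrak m)\sum_{x\in\mathfrak m}x^{-4}\bar x^{-2}=2L(f_3,4).$$

At $v_0$ we have $\tau=\gamma/3$ and $\Lambda=\mathfrak t^{-1}$. At $v_1$ we have $\delta\tau=-\bar\omega$ and $\delta\Lambda=\mathcal O$. In each of these two ideals $\mathfrak m$, the rows with $3\mid c$ form $\mathfrak{tm}$. The even rows form $\mathbb Ze+2\mathfrak m$, with $e=1$ and $e=\delta$ respectively. Since $e$ lies in neither $\mathfrak{pm}$ nor $\bar{\mathfrak p}\mathfrak m$,
$$o=\mathbf 1_{\mathfrak{pm}}+\mathbf 1_{\bar{\mathfrak p}\mathfrak m}-2\cdot\mathbf 1_{2\mathfrak m}.\tag{13}$$
In particular,
$$\sum_{\mathfrak m}\Psi(\mathfrak m)\sum_{x\in\mathfrak m}\frac{\beta(x)}{x^4\bar x^2}=\Big(\frac1{16}-\frac1{32}\Big)\Big(1+\frac9{27}\Big)\mathcal L=\frac{\mathcal L}{24}.$$

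We have $\kappa(\alpha x,\alpha y)=\alpha^{-4}\bar\alpha^{-2}\kappa(x,y)$. Also $v_0^3=-\frac18 15^{3/2}\Psi(\mathfrak t^{-1})$ and $v_1^3\delta^4\bar\delta^2=-\frac1815^{3/2}$. Averaging the two cases of Proposition 3 gives
$$\mu_5=-\frac{9\cdot15^{3/2}}{32\pi^5}\Big(2\Sigma-\frac{\mathcal L}6\Big),\qquad \Sigma=\sum_{\mathfrak m}\Psi(\mathfrak m)\sum_{x,y\in\mathfrak m}\phi_0(x,y)\kappa(x,y).\tag{14}$$
We shall prove that $\Sigma=-\frac{29}{12}\mathcal L$.

### 4.2 Brackets

For pairwise coprime integral ideals define
$$[\mathfrak a,\mathfrak b;\mathfrak c]=\sum_{\mathfrak m}\Psi(\mathfrak m)\sum_{x\in\mathfrak{ma},\ y\in\mathfrak{mb},\ z\in\mathfrak{mc}}\kappa(x,y).$$
This is antisymmetric in $\mathfrak a,\mathfrak b$ and independent of the class representatives. Scaling the summation lattice by an ideal $\mathfrak d$ divides it by $\Psi(\mathfrak d)$.

Define $U_{ij}$, $V_{ij}$, $W_{ij}$ from $[\mathfrak t,1;1]$, $[1,1;1]$, $[1,1;\mathfrak t]$ respectively, by multiplying entry $i$ by $\mathfrak p$ and entry $j$ by $\bar{\mathfrak p}$. An index $0$ means that the prime is not inserted. For example, $U_{32}=[\mathfrak t,\bar{\mathfrak p};\mathfrak p]$ and $V_{10}=[\mathfrak p,1;1]$.

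Complex conjugation swaps the two indices. So the diagonal entries are real, and $V_{12}=-V_{21}$ is purely imaginary.

Over $\mathbb F_2$, a triple with sum zero has exactly one zero entry, unless all three vanish. Hence
$$U_{i1}+U_{i2}+U_{i3}=hU_{i0},\qquad V_{i1}+V_{i2}+V_{i3}=hV_{i0},\qquad h=1+\frac2{\Psi(\bar{\mathfrak p})}=1+\frac\omega8.\tag{15}$$

Write $\operatorname{Tr}w=w+\bar w$, $T=U_{00}$ and $\xi=\omega U_{20}-U_{30}$. Let $\langle f,f'\rangle$ denote the sum $\Sigma$ with the weight $f(x)f'(y)$ in place of $\phi_0$. Symmetric weights contribute zero, and $(-1)^c=1-2o(c)$. So
$$\Sigma=-\tfrac23\langle o,1\rangle+6\langle o,\mathbf 1_{\mathfrak{tm}}\rangle-12\langle o,o\mathbf 1_{\mathfrak{tm}}\rangle .$$
Expanding by (13),
$$\langle o,1\rangle=\operatorname{Tr}V_{10}-2V_{11},\qquad\langle o,\mathbf 1_{\mathfrak{tm}}\rangle=2U_{22}-\operatorname{Tr}U_{20},$$
$$\langle o,o\mathbf 1_{\mathfrak{tm}}\rangle=-\tfrac18T-\operatorname{Tr}U_{21}+\tfrac18\operatorname{Tr}\big(\bar\omega(U_{01}+U_{02})\big).$$
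Eliminating $U_{21}$ and $U_{01}+U_{02}$ by (15), we obtain
$$\Sigma=-\tfrac23\operatorname{Tr}V_{10}+\tfrac43V_{11}+\tfrac32\operatorname{Tr}(2U_{30}+\bar\omega\xi)+\tfrac32\operatorname{Tr}\xi-12\operatorname{Tr}U_{32}-12U_{22}-\tfrac32T.\tag{16}$$

### 4.3 A six-term identity

**Lemma 4.** Let $a+b+c=0$ with $abc\neq0$. Wherever all terms are defined,
$$\sum_{\rm cyc}\Big(ab\,\kappa(x,y)+\frac1{|ab|^2}\kappa\Big(-\frac xa,\frac yb\Big)\Big)=0.\tag{17}$$
Here $(a,b,c)$ and $(x,y,z)$ are permuted cyclically together.

*Proof.* Put $X=x/a$, $Y=y/b$, $Z=z/c$. There is a number $w$ with $X-Y=cw$, $Y-Z=aw$ and $Z-X=bw$. Multiply (17) by $|abc|^2\overline{XYZ}$. Its two cyclic sums become
$$\sum_{\rm cyc}\frac{\bar x}{X^3}\cdot\frac{b^2Y-c^2Z}{aYZ}\qquad\text{and}\qquad\sum_{\rm cyc}\frac{\bar x}{X^3}\cdot\frac1w .$$
Since $b^2Y-c^2Z=a(X^2-YZ)/w$, the total is $(\bar x+\bar y+\bar z)/(wXYZ)=0$. ∎

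**Lemma 5.** Let $a,b,c\in\mathcal O\setminus\{0\}$ have sum zero and greatest common divisor $\mathfrak g$. Factor $(a)=\mathfrak{gaa}'$, $(b)=\mathfrak{gbb}'$, $(c)=\mathfrak{gcc}'$ into integral ideals. Then
$$\sum_{\rm cyc}\Big(ab\,[\mathfrak a,\mathfrak b;\mathfrak c]+\frac{\Psi(\mathfrak{ga}'\mathfrak b')}{|ab|^2}[\mathfrak b',\mathfrak a';\mathfrak c]\Big)=\Big(\frac{3(a\bar b-\bar ab)\Psi(\mathfrak g)}{|abc|^2}+\sum_{\rm cyc}\frac{a^3\bar b-\bar ab^3}{|c|^2\,\Psi(\mathfrak{ab})}\Big)\mathcal L .$$

*Proof.* Sum each term of (17), wherever it is defined, over the triples that occur in $[\mathfrak a,\mathfrak b;\mathfrak c]$.

The map $(x,y)\mapsto(-x/a,y/b)$ carries this lattice onto $(\mathfrak{ga}'\mathfrak b')^{-1}$ times the lattice of $[\mathfrak b',\mathfrak a';\mathfrak c]$. At primes not dividing $\mathfrak c$ this is immediate. At primes dividing $\mathfrak c$, both $a$ and $b$ generate $\mathfrak g$ locally, and it follows from $a\equiv-b\pmod{\mathfrak{gc}}$. So the total is the left side.

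By Lemma 4, only the four lines $w=0$, $x=0$, $y=0$, $z=0$ contribute.

On $w=0$ we have $(x,y,z)=\lambda(a,b,c)$ with $\lambda\in\mathfrak{mg}^{-1}$. Only the first cyclic sum is defined there. It equals $3(a\bar b-\bar ab)|abc|^{-2}\lambda^{-4}\bar\lambda^{-2}$.

On $z=0$ we have $y=-x\in\mathfrak{mab}$. The only defined term is
$$|ab|^{-2}\kappa(y/a,y/b)=(a^3\bar b-\bar ab^3)|c|^{-2}y^{-4}\bar y^{-2}.$$
The other two lines follow by cyclic symmetry. ∎

Apply Lemma 5 with the following five choices of $(a,b,c;\ \mathfrak a,\mathfrak b,\mathfrak c)$:
$$(\omega,\bar\omega,-1;\ \mathfrak p,\bar{\mathfrak p},1),\qquad(1,\omega,-\gamma;\ 1,\mathfrak p,\mathfrak t),\qquad(\omega,-2,\bar\gamma;\ \mathfrak p,1,1),$$
$$(1,\omega,-\gamma;\ 1,\mathfrak p,\bar{\mathfrak p}\mathfrak t),\qquad(1,2,-3;\ 1,\mathfrak p,\mathfrak t).$$
The third has $\mathfrak g=\mathfrak p$, and the others have $\mathfrak g=1$. In order, they give
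$$2\omega V_{13}-2\bar\omega V_{31}=\tfrac{5\delta}{32}\mathcal L,\tag{R1}$$
$$\gamma\xi-\tfrac83V_{12}-\tfrac23\bar\omega V_{31}=-\tfrac{19+65\omega}{288}\mathcal L,\tag{R2}$$
$$\tfrac92\omega T-72U_{32}-(4+3\omega)V_{10}+4V_{01}=-\tfrac{121+82\omega}{24}\mathcal L,\tag{R3}$$
$$\gamma(\omega U_{21}-U_{31})-\tfrac\omega6V_{10}=\tfrac{139-183\omega}{576}\mathcal L,\tag{R4}$$
$$6U_{20}-3\bar\omega U_{02}-2W_{10}+\bar\omega W_{01}=\tfrac\gamma9\mathcal L.\tag{R5}$$

For the sixth relation take $(a,b,c)=(1,1,-2)$ in (17):
$$\kappa(x,y)-2\kappa(y,z)-2\kappa(z,x)+\kappa(-x,y)+\tfrac14\kappa(y,z/2)+\tfrac14\kappa(z/2,x)=0.$$
Sum this over the triples of $[\mathfrak t,1;\mathfrak p]$. The first four terms give $2U_{30}+2W_{10}+2U_{20}$. The sixth gives $-\bar\omega U_{01}$.

In the fifth term, $(X,Y)=(y,z/2)$ runs over $\mathfrak m\times\mathfrak m\bar{\mathfrak p}^{-1}$, subject to $X\equiv Y$ modulo $\mathfrak t$. On $\mathbb F_3^2$ we have
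$$\mathbf 1_{X=Y}=1+3\cdot\mathbf 1_{X=Y=0}-\mathbf 1_{X=0}-\mathbf 1_{Y=0}-\mathbf 1_{X+Y=0}.$$
So this term gives $\bar\omega(\frac89V_{01}-U_{01}+U_{02}-W_{01})$.

The lines $x=0$ and $y=0$ contribute $6\mathcal L/\Psi(\mathfrak p)$ and $-6\mathcal L/\Psi(\mathfrak{pt})$. The other two lines contribute $0$. Thus
$$2U_{30}+2U_{20}+2W_{10}+\bar\omega\big(\tfrac89V_{01}-2U_{01}+U_{02}-W_{01}\big)=\tfrac{7\bar\omega}{18}\mathcal L.\tag{R6}$$

### 4.4 Elimination

Using (R1), we can write
$$V_{10}=A+B\omega,\qquad V_{13}=C\bar\omega+\tfrac5{64}\mathcal L$$
with $A,B,C$ real. The real and imaginary parts of $V_{11}+V_{12}=hV_{10}-V_{13}$ give
$$V_{11}=\frac{17A+B}{16}-\frac C2-\frac{5\mathcal L}{64},\qquad V_{12}=\delta\Big(\frac{A+9B}{16}+\frac C2\Big).$$
Then (R2) and (R3) give
$$\xi=\frac{2+\omega}{12}(A+9B)+\frac{20+2\omega}9C-\frac{82+19\omega}{432}\mathcal L,$$
$$U_{32}=\frac\omega{16}T-\frac\omega{24}A+\frac{16-11\omega}{72}B+\frac{121+82\omega}{1728}\mathcal L.$$

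By (15), relation (R4) reads
$$h\xi-\omega U_{22}+U_{33}+U_{32}-\omega\overline{U_{32}}=\frac{4+\omega}{36}V_{10}-\frac{227+161\omega}{1728}\mathcal L.$$
Compare coefficients of $\omega$ in the real basis $1,\omega$. This gives
$$U_{22}=\frac T{16}+\frac{13A+149B}{288}+\frac{19C}{36}-\frac{\mathcal L}{384}.$$

Finally, add (R5) and (R6). Substitute $U_{01}+U_{02}=hT-U_{03}$ and $4U_{20}=\bar\omega(U_{30}+\xi)$, and take the trace:
$$\operatorname{Tr}(2U_{30}+\bar\omega\xi)=2T-\frac49(A-7B)+\frac{13}{36}\mathcal L.$$

The terms of (16) therefore have the following coefficients.

| Term | $T$ | $A$ | $B$ | $C$ | $\mathcal L$ |
|---|---|---|---|---|---|
| $-\frac23\operatorname{Tr}V_{10}-\frac32T$ | $-3/2$ | $-4/3$ | $-2/3$ | $0$ | $0$ |
| $\frac43V_{11}$ | $0$ | $17/12$ | $1/12$ | $-2/3$ | $-5/48$ |
| $\frac32\operatorname{Tr}(2U_{30}+\bar\omega\xi)$ | $3$ | $-2/3$ | $14/3$ | $0$ | $13/24$ |
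| $\frac32\operatorname{Tr}\xi$ | $0$ | $5/8$ | $45/8$ | $7$ | $-61/96$ |
| $-12\operatorname{Tr}U_{32}$ | $-3/4$ | $1/2$ | $-7/2$ | $0$ | $-9/4$ |
| $-12U_{22}$ | $-3/4$ | $-13/24$ | $-149/24$ | $-19/3$ | $1/32$ |
| **Sum** | $0$ | $0$ | $0$ | $0$ | $-29/12$ |

So $\Sigma=-\frac{29}{12}\mathcal L$, and $2\Sigma-\mathcal L/6=-5\mathcal L=-10L(f_3,4)$. By (14),
$$\mu_5=\frac{90\cdot15^{3/2}}{32\pi^5}L(f_3,4)=6\Big(\frac{\sqrt{15}}{2\pi}\Big)^5L(f_3,4).\qquad∎$$
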